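# Smooth, compactly supported, nonradial steady states of the SQG equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonnegative, nonradial stationary solutions in $C_c^\infty(\mathbb R^2)$ for the surface quasi-geostrophic (SQG) equation and for all generalized SQG equations. They exist with $m$-fold symmetry for every $m\ge2$, and so do rotating solutions with any prescribed angular velocity. Every compactly supported continuous radial function is a uniform limit of such solutions. Near a monotone vortex we find the exact Hölder regularity at which nonradial steady states disappear. For SQG they accumulate at the vortex in $C^1$, but not in $C^{1,\alpha}$ for any $\alpha>0$.

## 1. Introduction

Fix $0<s<1$ and let $Kg=(-\Delta)^{-s}g=c_s|x|^{2s-2}*g$ on $\mathbb R^2$. The generalized SQG equation is
$$\partial_t\theta+\nabla^\perp K\theta\cdot\nabla\theta=0,\qquad \nabla^\perp=(\partial_2,-\partial_1).$$
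SQG is the case $s=\frac12$, and the limit $s=1$ is the Euler equation. The function $\theta(e^{-i\Omega t}x)$ is a solution exactly when
$$\nabla^\perp\Psi\cdot\nabla\theta=0,\qquad \Psi:=K\theta+\tfrac12\Omega|x|^2. \tag{1}$$
We call a solution $\theta\in C_c^\infty(\mathbb R^2)$ of (1) an **$\Omega$-equilibrium**, and a **steady state** if $\Omega=0$. Radial functions are always equilibria. The problem considered here is whether nonradial steady states exist.

### Previous results

For the Euler equation the corresponding questions have been answered. Gómez-Serrano, Park, Shi and Yao [10] proved that a smooth, compactly supported, nonnegative stationary vorticity is radial. Without the sign condition, compactly supported flows that are not locally radial were found by Enciso, Fernández and Ruiz [6] in $C^k$, and by Enciso and Fernández [5] in $C^\infty$.

For $s<1$ the best results known to me are the following.

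* Gómez-Serrano [9] constructed nonradial stationary annular patches. Hassainia and Wheeler [11] obtained stationary configurations of several patches. These solutions are discontinuous.
* Castro, Córdoba and Gómez-Serrano [2] gave a computer-assisted construction of classical, compactly supported, 3-fold rotating solutions of SQG. Ao, Dávila, del Pino, Musso and Wei [1] constructed concentrated travelling and rotating solutions.
* The first smooth nonradial stationary solutions of SQG with finite energy are due to Castro, Fernández and García [3], in August 2026. They have $s=\frac12$ and $\theta=(K\theta)^3$. They change sign, have a large order of symmetry, and are not compactly supported.

I know of no earlier nonradial steady state in $C_c^\infty$ for any $s<1$. The symmetry theorems of [10] for $s<1$ need a simple connectivity hypothesis, so they do not decide whether nonnegativity alone forces radial symmetry.

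### New results

Let $D_m$ be the group generated by the rotation through $2\pi/m$ and the reflection $x_2\mapsto-x_2$. Let $B_L$ be the open disc of radius $L$ about the origin. We say that $\theta$ has **type $m$** if the group of isometries preserving it is exactly $D_m$ and it has a closed regular level curve that is not a circle. In particular, $\theta$ is then not a sum of radial functions with disjoint supports.

**Theorem 1 (existence).** Let $0<s<1$, $m\ge2$ and $\Omega\in\mathbb R$, with $\Omega=0$ allowed. There is a one-parameter family of nonnegative $\Omega$-equilibria of type $m$. The set $\{\theta>0\}$ can be taken to be a smooth strictly convex domain, or a smooth annular domain.

**Theorem 2 (density).** Let $0<s<1$, $\Omega\in\mathbb R$, and let $\theta_0\in C_c(B_L)$ be radial. Then $\theta_0$ is a uniform limit of $\Omega$-equilibria in $C_c^\infty(B_L)$, each of type $m$ for some $m\ge2$. They can be taken nonnegative if $\theta_0\ge0$.

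Write $C^\beta=C^{\lfloor\beta\rfloor,\beta-\lfloor\beta\rfloor}$, with the classical meaning when $\beta$ is an integer.

**Theorem 3 (sharp threshold).** Let $0<s<1$, and let $\theta_0\in C_c^\infty(B_L)$ be radial, nonincreasing and nonzero.

(a) If $0<\beta\le 2-2s$, then for every $m\ge2$ the function $\theta_0$ is a $C^\beta$ limit of nonnegative steady states of type $m$ in $C_c^\infty(B_L)$.

(b) If $\beta>2-2s$, then every steady state in $C_c^\infty(B_L)$ that is sufficiently close to $\theta_0$ in $C^\beta$ is radial about some point.

In particular, the Euler rigidity theorem of [10] fails for every $s<1$.

### Method

We start from the idea of García, Hmidi and Mateu [8]. They replace the degenerate transport equation by an integral equation whose nonlinearity is read off from a monotone radial profile. They study its Fourier modes through positivity, without explicit formulas.

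Here the profile is not monotone, and each monotone layer carries its own nonlinearity, as in [5, 6]. The two-layer geometry is suggested by [9]. Since $\Omega$ is prescribed, the profile itself must serve as the bifurcation parameter. Three further ingredients complete the construction:

1. A stagnation circle between the layers always yields the transversality condition.
2. A finite-rank change of the nonlinearity removes any radial kernel.
3. A small copy of the two-layer profile can be inserted at the centre of another vortex.

Theorem 3 is in the spirit of Lin and Zeng's threshold for Couette flow [12].

### Standard tools

We use the Hilbert space $\dot H^s=\{U\in L^{2/(1-s)}(\mathbb R^2):[U]<\infty\}$, where
$$[U]^2=\|(-\Delta)^{s/2}U\|_2^2=C\iint\frac{|U(x)-U(y)|^2}{|x-y|^{2+2s}}\,dx\,dy .$$
It contains $C_c^\infty$ densely. It embeds continuously in $L^{2/(1-s)}$ and compactly in $L^2_{\rm loc}$. Its inner product satisfies $\langle KG,U\rangle=\int GU$ for compactly supported $G\in L^2$.

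**(S) Smoothing** (see [13] for the Hölder estimates). On functions supported in a fixed disc, $K$ is bounded from $L^\infty$ to $C^\beta$ for $\beta<2s$. It is bounded from $C^\beta$ to $C^{\beta+2s}$ when neither exponent is an integer, and from $H^\beta$ to $H^{\beta+2s}_{\rm loc}$.

**(CR) Crandall–Rabinowitz [4].** Let $Y$ be a Banach space, and let $\mathcal G$ be a smooth map from a neighbourhood of $0$ in $\mathbb R\times Y$ to $Y$, with $\mathcal G(\tau,0)=0$. Put $\mathcal L_\tau=D_h\mathcal G(\tau,0)$. Suppose that $\mathcal L_0$ is Fredholm of index zero with one-dimensional kernel $\mathbb RU$, and that $\partial_\tau\mathcal L_\tau U|_{\tau=0}\notin\operatorname{Ran}\mathcal L_0$. Then $\mathcal G$ has a continuous curve of zeros $(\tau(\sigma),h_\sigma)$ with $\tau(0)=0$ and $h_\sigma=\sigma U+o(\sigma)$.

**(FW) Felmer–Wang [7, Theorem 1.2].** Let $F:[0,\infty)\to\mathbb R$ be locally Lipschitz and vanish near $0$. Then a positive classical solution of $(-\Delta)^s\psi=F(\psi)$ in $\mathbb R^2$ with $\psi=O(|x|^{2s-2})$ at infinity is radial about some point. (This is a special case of their theorem: their condition (F2) holds here with an arbitrarily large exponent.)

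## 2. Radial profiles and principal eigenvalues

We use polar coordinates $(r,\alpha)$. A **profile** is a radial function in $C_c^\infty(\mathbb R^2)$, and a prime denotes $d/dr$.

A profile $\theta$ is **$\Omega$-admissible** if $\Psi'\neq0$ on $\operatorname{supp}\theta'\subset[0,\infty)$, with $\Psi$ as in (1). Since $\Psi'(0)=0$, an admissible profile is constant near the origin. Its **potential** is the smooth radial function
$$V=\theta'/\Psi'\ \text{ on }\operatorname{supp}\theta',\qquad V=0\ \text{ elsewhere}.$$

For $n\ge1$ let $\mathcal H_n\subset\dot H^s$ be the closed subspace of functions $u(r)\cos n\alpha$. For any bounded, compactly supported radial $V$, the operator $T_VU=K(VU)$ is compact and self-adjoint on $\mathcal H_n$. The top of its spectrum is
$$\mu_n(V)=\sup_{0\ne U\in\mathcal H_n}\frac{\int VU^2}{[U]^2}\ \ge0 .$$
It is an eigenvalue whenever it is positive. We do not assume that $V$ has a sign.

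**Lemma 4.** For bounded, compactly supported radial potentials:

(a) $|\mu_n(V)-\mu_n(W)|\le C\|V-W\|_{L^{1/s}}$.

(b) $\mu_n(V)\to0$ as $n\to\infty$.

(c) If $A_\varepsilon\to A$ and $B_\varepsilon\to B$ in $L^{1/s}$ as $\varepsilon\to0$, then
$$\mu_n\big(A_\varepsilon+\varepsilon^{-2s}B_\varepsilon(\cdot/\varepsilon)\big)\to\max\{\mu_n(A),\mu_n(B)\}.$$

*Proof.* Part (a) follows from the Hölder and Sobolev inequalities.

For (b), unit vectors $U_n\in\mathcal H_n$ are mutually orthogonal. They therefore tend to zero weakly in $\dot H^s$, and strongly in $L^2_{\rm loc}$.

For (c), the rescaling preserves the $L^{1/s}$ norm, so by (a) we may take $A_\varepsilon=A$ and $B_\varepsilon=B$. The dilations $S_\varepsilon U=\varepsilon^{s-1}U(\cdot/\varepsilon)$ are unitary on $\mathcal H_n$ and tend weakly to zero. The operator in question is $T_A+S_\varepsilon T_BS_\varepsilon^{-1}$.

Up to an arbitrarily small error in norm, replace $T_A$ and $T_B$ by finite parts $\sum a_i\,e_i\otimes e_i$ and $\sum b_j\,f_j\otimes f_j$ of their spectral decompositions. The Gram matrix of the vectors $e_i$, $S_\varepsilon f_j$ tends to the identity. Hence the top of the spectrum of the sum tends to $\max_{i,j}\{0,a_i,b_j\}$. ∎

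For $a>0$ and distinct $r,\rho>0$, put
$$J^a_n(r,\rho)=\int_0^{2\pi}\frac{\cos n\alpha\,d\alpha}{|r-\rho e^{i\alpha}|^{2a}}=\frac{2\pi}{\Gamma(a)}\int_0^\infty t^{a-1}e^{-t(r^2+\rho^2)}I_n(2tr\rho)\,dt .$$
The modified Bessel functions satisfy $I_n>I_{n+1}>0$ on $(0,\infty)$. Therefore
$$J_n^a>J_{n+1}^a>0. \tag{2}$$

**Lemma 5.** Let $V\in C_c^\infty$ be radial, with $\mu_n(V)>0$. Then $\mu_k(V)<\mu_n(V)$ for all $k>n$. The eigenspace of $\mu_n(V)$ in $\mathcal H_n$ is spanned by one smooth function $\phi(r)\cos n\alpha$, with $\phi>0$ on $(0,\infty)$.

*Proof.* For $U=u(r)\cos n\alpha$ we have $\int VU^2=\pi\int Vu^2r\,dr$, and $[U]^2$ equals
$$E_n(u)=C\iint\Big[\big(u(r)^2+u(\rho)^2\big)J^{1+s}_0-2u(r)u(\rho)J^{1+s}_n\Big]r\rho\,dr\,d\rho ,$$
with $C$ independent of $n$. By (2), $E_n(|u|)<E_k(u)$ whenever $k>n$ and $0<E_k(u)<\infty$. If $\mu_k>0$, applying this to a maximizer gives $\mu_k<\mu_n$. If $\mu_k=0$ there is nothing to prove.

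By (2) again, $E_n(|u|)<E_n(u)$ if $u$ changes sign. So an eigenfunction $U=\phi\cos n\alpha$ for $\mu_n$ has $\phi\ge0$, after changing its sign if necessary. It is smooth and bounded by (S).

Suppose that $\phi(r_0)=0$ for some $r_0>0$, and put $x_0=(r_0,0)$. Then $U(y)=O(|y-x_0|^2)$, and
$$0=\mu_n^{-1}(VU)(x_0)=(-\Delta)^sU(x_0)=-C\int_0^\infty\phi(\rho)J_n^{1+s}(r_0,\rho)\,\rho\,d\rho<0 .$$
This is impossible, so $\phi>0$. An eigenspace of dimension at least two would contain a nonzero element with $\phi(1)=0$. Hence the eigenvalue is simple. ∎

**Lemma 6.** Let $\theta\neq0$ be a nonincreasing profile. Then $(K\theta)'<0$ on $(0,\infty)$ and $(K\theta)''(0)<0$. If $\theta$ is also constant near the origin, then it is $0$-admissible and its potential satisfies $\mu_m(V)<1$ for all $m\ge2$.

*Proof.* From $\partial_1K\theta=K(\theta'\cos\alpha)$ we get
$$(K\theta)'(r)=c_s\int_0^\infty J_1^{1-s}(r,\rho)\theta'(\rho)\rho\,d\rho<0 .$$
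Integration by parts gives
$$(K\theta)''(0)=\tfrac12(K\Delta\theta)(0)=(1-s)c_s\int_{\mathbb R^2}|y|^{2s-3}\theta'(|y|)\,dy<0 .$$

If $\theta$ is constant near the origin, it is therefore admissible. The function $\partial_1K\theta=K(V\partial_1K\theta)$ is an eigenfunction of $T_V$ in $\mathcal H_1$ with eigenvalue $1$. Its inner product with the principal eigenfunction of Lemma 5 is $\pi\int\theta'\phi\,r\,dr\ne0$. Thus $\mu_1(V)=1$, and Lemma 5 gives $\mu_m(V)<1$. ∎

## 3. A bifurcation criterion

Let $m\ge 2$. Call an $\Omega$-admissible profile $\theta$ **$m$-critical** if

* its potential satisfies $\mu_m(V)=1$, and
* $\theta$ is constant on an interval $[r_1,r_2]\subset(0,\infty)$ with $\Psi'(r_1)\Psi'(r_2)<0$.

We call this interval the **plateau**. No further nondegeneracy condition is needed.

**Proposition 7.** Let $\theta\in C_c^\infty(B_L)$ be $m$-critical. There are $\eta\in C_c^\infty((r_1,r_2))$ and, for small $\sigma$, $\Omega$-equilibria
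$$\theta^\sigma=(\theta+\tau(\sigma)\eta)\circ X_\sigma\in C_c^\infty(B_L).$$
Here the $X_\sigma$ are diffeomorphisms of $\mathbb R^2$. As $\sigma\to0$, we have $\tau(\sigma)\to0$ and $X_\sigma-\mathrm{id}\to0$ in every $C^k$. For $\sigma\ne0$, the function $\theta^\sigma$ has type $m$.

In particular, if $\theta\ge0$ and $\theta>0$ on the plateau, then for small $\sigma$ we have $\theta^\sigma\ge0$ and $\{\theta^\sigma>0\}=X_\sigma^{-1}(\{\theta>0\})$.

*Proof.* Let $U=\phi(r)\cos m\alpha$ be the eigenfunction from Lemma 5, so that $U=K(VU)$.

**Step 1: choice of $\eta$.** Let $r_0$ be the first zero of $\Psi'$ in $(r_1,r_2)$. For $\eta\in C_c^\infty((r_1,r_0))$ and small $\tau$, the profile $\theta_\tau=\theta+\tau\eta$ is admissible. Its relative stream function is $\Psi_\tau=\Psi+\tau K\eta$, and its potential $V_\tau$ satisfies
$$\dot V:=\partial_\tau V_\tau|_{\tau=0}=\frac{\eta'-V\,(K\eta)'}{\Psi'} .$$

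Put $g=\phi^2/\Psi'$ where $\Psi'\ne0$. The function $Vg$, extended by zero, is smooth and compactly supported in $(0,\infty)$. Hence $K(Vg\cos\alpha)=q(r)\cos\alpha$ with $q$ bounded. Using $(K\eta)'\cos\alpha=K(\eta'\cos\alpha)$ and the symmetry of $K$, we find
$$\int\dot VU^2\,dx=\pi\int_{r_1}^{r_0}\eta'\,(g-q)\,r\,dr .$$

Since $\phi(r_0)>0$ and $\Psi'(r_0)=0$, the function $(g-q)r$ is unbounded on $(r_1,r_0)$. In particular it is not constant. We can therefore fix $\eta$ such that
$$\int\dot VU^2\,dx\neq0. \tag{3}$$

**Step 2: a finite-rank correction.** Let $Y$ be the space of continuous $D_m$-invariant functions on $\overline{B_L}$, with the supremum norm. For $h\in Y$ let
$$\Pi h=\sum_j\ell_j(h)\,z_j(r)$$
be a Bernstein polynomial on $[0,L]$ of the angular mean of $h$. The sum is finite, the $z_j$ are polynomials, and the $\ell_j$ are bounded linear functionals.

On radial functions, $T_V$ is compact and $\Pi\to I$ strongly as the degree increases. Fix the degree so large that
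$$\|(I-\Pi)T_V\|<1\quad\text{on the radial functions in }Y. \tag{4}$$

**Step 3: the integral equation.** Put $S=\operatorname{supp}\theta'\cup\operatorname{supp}\eta$. Choose an open set $N$ with $S\subset N\Subset(0,L)$ and $\Psi'\ne0$ on $\overline N$. Choose $\rho>0$ and $\chi\in C_c^\infty(N;[0,1])$ with $\chi=1$ on the $2\rho$-neighbourhood of $S$.

For $r\in\overline N$ and small $(y,\tau,c)$, where $c=(c_j)$, the implicit function theorem gives a smooth solution $\xi=\xi(r,y,\tau,c)$ of
$$\Psi_\tau(r+\xi)+\sum_jc_jz_j(r+\xi)=\Psi_\tau(r)+y. \tag{5}$$
It satisfies $|\xi|<\rho$ and
$$\xi=\frac{y-\sum_j c_jz_j(r)}{\Psi_\tau'(r)}+O(y^2+|c|^2). \tag{6}$$

For small $(\tau,h)\in\mathbb R\times Y$ define
$$R(x)=r+\chi(r)\,\xi\big(r,h(x),\tau,\ell(h)\big),\qquad r=|x|,$$
$$\mathcal G(\tau,h)=h-K\big[\theta_\tau(R)-\theta_\tau(r)\big]\big|_{\overline{B_L}} .$$
The bracket is a smooth function of $(x,h(x),\tau,\ell(h))$ that vanishes for $r\notin\operatorname{supp}\chi$. So $\mathcal G$ is a smooth map into $Y$, and $\mathcal G(\tau,0)=0$.

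Suppose that $\mathcal G(\tau,h)=0$. Repeated use of (S) shows that $h$ is smooth, with bounds in every $C^k$ that are uniform for small $(\tau,h)$. We claim that $\tilde\theta=\theta_\tau(R)$ solves (1). Its relative stream function on $B_L$ is $\tilde\Psi=\Psi_\tau+h$.

* Where $\operatorname{dist}(r,S)>\rho$, we have $R\notin S$. Hence $\nabla\tilde\theta=0$.
* Where $\operatorname{dist}(r,S)<2\rho$, equation (5) gives $\tilde\Psi=\Psi_\tau(R)+\sum_j\ell_j(h)z_j(R)$. Hence $\nabla\tilde\Psi$ and $\nabla\tilde\theta$ are both multiples of $\nabla R$.

This proves the claim.

**Step 4: the linearization.** By (6),
$$\mathcal L_\tau h=h-K\big[V_\tau(h-\Pi h)\big].$$
This is a compact perturbation of the identity, and it commutes with the angular Fourier projections. We compute $\ker\mathcal L_0$ mode by mode.

If $h$ is radial and $\mathcal L_0h=0$, then $v=(I-\Pi)h$ satisfies $v=(I-\Pi)T_Vv$. By (4), $v=0$, and so $h=T_Vv=0$.

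If $h=u(r)\cos km\alpha$ with $k\ge1$ and $\mathcal L_0h=0$, then $\Pi h=0$. Thus $K(Vh)$ extends $h$ to a fixed point of $T_V$ in $\mathcal H_{km}$. By Lemma 5, $h=0$ if $k\ge2$, and $h\in\mathbb RU$ if $k=1$. Hence $\ker\mathcal L_0=\mathbb RU$.

The functional $\Lambda(f)=\int VUf$ vanishes on the range of $\mathcal L_0$, because
$$\Lambda(\mathcal L_0h)=\int VUh-\int UV(h-\Pi h)=\int VU\,\Pi h=0 .$$
On the other hand, $\Lambda(\partial_\tau\mathcal L_\tau U|_{\tau=0})=-\int\dot VU^2\neq0$ by (3). So (CR) gives zeros $(\tau(\sigma),h_\sigma)$ of $\mathcal G$ with $h_\sigma=\sigma U+o(\sigma)$.

**Step 5: geometry.** The uniform bounds of Step 3 and interpolation give $h_\sigma\to0$ in every $C^k$. Let $R_\sigma$ be the corresponding function $R$. The map $X_\sigma(x)=R_\sigma(x)x/|x|$ is the identity for $r\notin\operatorname{supp}\chi$, and it tends to the identity in every $C^k$. It is therefore a diffeomorphism for small $\sigma$.

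By (6), $\theta^\sigma=\theta_{\tau(\sigma)}+\sigma V\phi\cos m\alpha+o(\sigma)$ uniformly. For small $\sigma\ne0$, the $m$-th angular mode of $\theta^\sigma$ is thus nonzero.

The symmetry group of $\theta^\sigma$ contains $D_m$. It fixes the centre of mass of $|\theta^\sigma|$, which is the origin, and hence it preserves the $m$-th mode. So it equals $D_m$.

Finally, if $\theta'(a)\ne0$, then $\{R_\sigma=a\}$ is a closed regular level curve of $\theta^\sigma$, given by
$$r=a-\sigma\frac{\phi(a)}{\Psi'(a)}\cos m\alpha+o(\sigma).$$
It is $D_m$-invariant and $r$ is not constant on it, so it is not a circle. ∎

## 4. Two-layer profiles and the proof of Theorem 1

Write $t=\log r$. For $t\neq0$ define
$$k_n(t)=c_s\int_0^{2\pi}\frac{\cos n\alpha\,d\alpha}{(2\cosh t-2\cos\alpha)^{1-s}},\qquad \kappa(t)=e^{-st}k_1(t).$$
These kernels are locally integrable. For $g\in C_c^\infty(\mathbb R)$, a change of variables gives
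$$K\big(r^{-1-s}g(t)\cos n\alpha\big)=r^{s-1}(k_n*g)(t)\cos n\alpha. \tag{7}$$

Expand $(1-z)^{s-1}=\sum_j a_jz^j$, where all $a_j>0$. Since $2\cosh t-2\cos\alpha=e^{|t|}\,|1-e^{-|t|+i\alpha}|^2$, we obtain
$$k_n(t)=2\pi c_s\sum_{j\ge0}a_ja_{j+n}\,e^{-(2j+n+1-s)|t|}. \tag{8}$$
Thus $k_n$ is even, positive and decreasing in $|t|$.

Because $s<1$, formula (8) also shows that $\kappa$ is strictly increasing on $(-\infty,0)$, strictly decreasing on $(0,\infty)$, and tends to $0$ at $\pm\infty$. Its two one-sided limits at $0$ agree. We denote their common value by $\kappa(0)\in(0,\infty]$. (For Euler, the analogue of $\kappa$ is constant on $(-\infty,0)$, and the construction below fails.)

For $\delta>0$, let $p=p_\delta$ be a smooth even probability density that is positive exactly on $(-\delta,\delta)$. Put
$$P(r)=P_\delta(r)=\int_{\log r}^\infty p,\qquad w=\kappa*p .$$
Then $P$ is a smoothed indicator of the unit disc. By (7) with $n=1$,
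$$P'=-r^{-1}p(t),\qquad (KP)'=-r^{2s-1}w(t). \tag{9}$$

For $d>2\delta$ consider the nonnegative profile
$$\Theta_d(r)=P(r)-P(e^dr).$$
Its derivative is supported on the **inner layer** $|t+d|\le\delta$ and the **outer layer** $|t|\le\delta$. Between the layers, $\Theta_d=1$. As in (9),
$$\Theta_d'=-r^{-1}\big(p(t)-p(t+d)\big),\qquad (K\Theta_d)'=-r^{2s-1}\big(w(t)-w(t+d)\big). \tag{10}$$

**Lemma 8.** For each $m\ge2$ there are $\delta,\gamma>0$ and $d_1>d_0>4\delta$ such that the following hold whenever $|\omega|\le\gamma$.

(i) For $d\in[d_0,d_1]$, the function $(K\Theta_d)'+\omega r$ is positive on the inner layer and negative on the outer layer. In particular $\Theta_d$ is $\omega$-admissible.

(ii) The corresponding potentials $W_{d,\omega}$ satisfy $\mu_m(W_{d_0,\omega})>1>\mu_m(W_{d_1,\omega})$.

*Proof.* By compactness and Lemma 4(a), it is enough to treat $\omega=0$. Write $W_d=W_{d,0}$.

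*Choice of $d_0$.* Since $|\cos\alpha-\cos m\alpha|\le C(1-\cos\alpha)$, dominated convergence shows that
$$D=\lim_{t\to0}\big(k_1(t)-k_m(t)\big)$$
exists and is finite. As $d\downarrow0$ we have $k_1(d)+k_m(d)-D=2k_m(d)+o(1)$, and $k_m(d)$ stays bounded away from zero by (8). Fix $d_0>0$ with
$$k_1(d_0)+k_m(d_0)>D. \tag{11}$$

*Admissibility.* For all small $\delta<d_0/4$,
$$\inf_{|t|\le2\delta}\kappa(t)>\max\{\kappa(d_0/2),\kappa(-d_0/2)\}.$$
It follows that $w(t)>w(t\pm d)$ for $|t|\le\delta$ and all $d\ge d_0$. By (10), this proves the signs in (i) for all $d\geq d_0$. Moreover $W_d\geq0$, and
$$W_d=A_d^++e^{2sd}A_d^-(e^d\,\cdot),\qquad A_d^\pm(r)=\frac{r^{-2s}p(t)}{w(t)-w(t\pm d)}, \tag{12}$$
where $A_d^\pm=0$ for $|t|>\delta$.

*Nearby layers.* Take $d=d_0$, and put
$$g(t)=p(t)+p(t+d),\qquad G=r^{-1-s}g(t)\cos m\alpha,\qquad U=KG .$$
Then $[U]^2=\int GU$. The Cauchy–Schwarz inequality on $\{W_d>0\}$ gives $(\int GU)^2\le\int W_dU^2\cdot\int G^2/W_d$. Therefore
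$$\mu_m(W_d)\ge\frac{\int GU}{\int G^2/W_d}. \tag{13}$$
By (7) and (12),
$$\int GU=\pi\int(p*p)(t)\,\big[2k_m(t)+k_m(t+d)+k_m(t-d)\big]\,dt,$$
$$\int \frac{G^2}{W_d}=\pi\int(p*p)(t)\,\big[2\kappa(t)-\kappa(t+d)-\kappa(t-d)\big]\,dt .$$

The function $p*p$ is an even probability density supported in $[-2\delta,2\delta]$. We may therefore replace the term $2\kappa(t)$ by $2\cosh(st)k_1(t)$. Since $k_1(t)\le C|t|^{2s-2}$, we have $\cosh(st)k_1(t)-k_m(t)\to D$ as $t\to0$. Consequently
$$\lim_{\delta\to0}\Big(\int GU-\int \frac{G^2}{W_d}\Big)=2\pi\big[k_m(d_0)+\cosh(sd_0)k_1(d_0)-D\big],$$
which is positive by (11). Fix $\delta$ small. Then (13) gives $\mu_m(W_{d_0})>1$.

*Distant layers.* As $d\to\infty$, both $A_d^+$ and $A_d^-$ tend uniformly to $V_P=r^{-2s}p/w$, which is the potential of $P$. By (12), Lemma 4(c) and Lemma 6,
$$\mu_m(W_d)\to\mu_m(V_P)<1 .$$
Take $d_1$ large. ∎

**Proof of Theorem 1.** If $\theta$ is an $\Omega$-equilibrium, then $\lambda\theta$ is a $\lambda\Omega$-equilibrium. So we may assume $|\Omega|\le\gamma$.

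The function $d\mapsto\mu_m(W_{d,\Omega})$ is continuous by Lemma 4(a). By Lemma 8(ii) it equals $1$ at some $d\in(d_0,d_1)$. By Lemma 8(i), this $\Theta_d$ is $m$-critical, with plateau $[e^{-d+\delta},e^{-\delta}]$. Proposition 7 gives the required family, with annular positivity sets.

For convex positivity sets, use instead the profiles $P(r)-(1-\lambda)P(e^dr)$ with $\lambda>0$ small. They have the same layers. Their derivatives, and those of their stream functions, differ from the previous ones by $O(\lambda)$, uniformly in $d\in[d_0,d_1]$. So (i) and (ii) persist, and the same argument applies.

These profiles are positive exactly on the disc $\{r<e^\delta\}$. The image of a disc under a diffeomorphism sufficiently $C^2$-close to the identity is strictly convex. ∎

## 5. Inserting a small vortex: proof of Theorem 2

For a profile $Z$, write $Z^{[\varepsilon]}=\varepsilon^{2-2s}Z(\cdot/\varepsilon)$. Then $KZ^{[\varepsilon]}=\varepsilon^2(KZ)(\cdot/\varepsilon)$.

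**Lemma 9.** Let $\theta$ be $\Omega$-admissible with potential $V$, and put $\omega=\Psi''(0)$. Let $Z$ be $\omega$-admissible with potential $W$. For small $\varepsilon$, the profile $\theta+Z^{[\varepsilon]}$ is $\Omega$-admissible, and the derivatives of its two summands have disjoint supports. Its relative stream function $\Psi_\varepsilon$ and its potential $V_\varepsilon$ satisfy
$$\Psi_\varepsilon''(0)=\omega+(KZ)''(0),\qquad \mu_m(V_\varepsilon)\to\max\{\mu_m(V),\mu_m(W)\}.$$

*Proof.* The supports are disjoint because $\theta$ is constant near the origin. We have
$$\Psi_\varepsilon'(r)=\Psi'(r)+\varepsilon(KZ)'(r/\varepsilon),$$
which gives the formula for $\Psi_\varepsilon''(0)$. It also gives
$$\Psi_\varepsilon'\to\Psi',\qquad \varepsilon^{-1}\Psi_\varepsilon'(\varepsilon\rho)\to\omega\rho+(KZ)'(\rho), \tag{14}$$
uniformly on bounded intervals.

The first limit does not vanish on $\operatorname{supp}\theta'$, and the second does not vanish on $\operatorname{supp}Z'$. This proves admissibility. It also shows that $V_\varepsilon=A_\varepsilon+\varepsilon^{-2s}B_\varepsilon(\cdot/\varepsilon)$, where $A_\varepsilon\to V$ and $B_\varepsilon\to W$ uniformly, with fixed supports. Apply Lemma 4(c). ∎

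**Lemma 10.** Fix $m\ge2$ and the data of Lemma 8. Let $\theta$ be $\Omega$-admissible with $\mu_m(V)<1$, and let $\lambda>0$ satisfy $|\Psi''(0)|\le\gamma\lambda$. Then for every small $\varepsilon$ there is $d\in[d_0,d_1]$ such that $\theta+\lambda\Theta_d^{[\varepsilon]}$ is $m$-critical, with plateau $[\varepsilon e^{-d+\delta},\varepsilon e^{-\delta}]$.

*Proof.* Put $\omega=\Psi''(0)$. The profile $Z=\lambda\Theta_d$ is $\omega$-admissible, with potential $W_{d,\omega/\lambda}$.

The limits (14) are uniform in $d\in[d_0,d_1]$. So for small $\varepsilon$ the whole family $\theta+\lambda\Theta_d^{[\varepsilon]}$ is admissible, and $\Psi_\varepsilon'$ has opposite signs at the two ends of the plateau.

The value of $\mu_m$ along this family is continuous in $d$. By Lemmas 8 and 9, for small $\varepsilon$ it is greater than $1$ at $d_0$ and less than $1$ at $d_1$. Hence it equals $1$ at some $d$. ∎

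**Proof of Theorem 2.** We first approximate $\theta_0$ by admissible profiles. Take a fine partition $0=r_0<r_1<\dots<r_N<L$ with $\operatorname{supp}\theta_0\subset B_{r_N}$. Choose numbers $c_j$ close to $\theta_0(r_j)$ for $1\le j\le N$, all positive if $\theta_0\geq0$. Put $c_{N+1}=0$ and
$$h_j=c_j-c_{j+1},\qquad t_j=\log r_j,\qquad \theta=\sum_{j=1}^Nh_j\,P_\varrho(r/r_j).$$
For a small layer width $\varrho$, this profile is uniformly close to $\theta_0$ and supported in $B_L$. It is nonnegative if $\theta_0$ is. By (9),
$$r^{1-2s}\Psi'(r)=\Omega r^{2-2s}-\sum_ih_i\,(\kappa*p_\varrho)(t-t_i). \tag{15}$$

Suppose that $\kappa(0)=\infty$. Choose the $c_j$ so that every $h_j$ is nonzero. On the layer $|t-t_j|\le\varrho$, the term $i=j$ in (15) tends uniformly to infinity in modulus as $\varrho\to0$. The other terms stay bounded.

Suppose instead that $\kappa(0)<\infty$. Then $\kappa$ is continuous, and on the same layer (15) tends uniformly to
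$$\Omega r_j^{2-2s}-\sum_ih_i\,\kappa(t_j-t_i).$$
These are $N$ nonconstant affine functions of $(c_1,\dots,c_N)$. Choose the $c_j$ so that none of them vanishes.

In either case, $\theta$ is $\Omega$-admissible for small $\varrho$.

By Lemma 4(b), we can now choose $m\geq2$ with $\mu_m(V)<1$. Then choose $\lambda$ as in Lemma 10. We obtain $m$-critical profiles $\theta+\lambda\Theta_d^{[\varepsilon]}$ within uniform distance $\lambda\varepsilon^{2-2s}$ of $\theta$. If $\theta\ge0$, they are nonnegative and positive on the plateau. Proposition 7 completes the proof. ∎

## 6. Proof of Theorem 3

Throughout this section $\Omega=0$.

### Part (a)

It suffices to treat $\beta=2-2s\in(0,2)$. At this exponent, the $C^\beta$ seminorm of $Z^{[\varepsilon]}$ does not depend on $\varepsilon$, so we need Lemma 10 with a small $\lambda$. We achieve this by first reducing $|\Psi''(0)|$ with many shallow dents at separated scales. Fix $m$ and the data of Lemma 8.

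*Flattening the centre.* Replace $\theta_0'$ by $(1-P(r/\varepsilon))\theta_0'$, keeping the function unchanged for $r\geq e^\delta\varepsilon$. Since $|\nabla\theta_0(x)|\le C|x|$, the change is $O(\varepsilon^{2-k})$ in $C^k$ for $k=0,1,2$. It therefore tends to zero in $C^\beta$.

So we may assume that $\theta_0$ is a positive constant near the origin. By Lemma 6 it is admissible, its potential has $\mu_m<1$, and $\omega_0:=(K\theta_0)''(0)<0$.

*Slowing the rotation at the centre.* Put
$$\nu=-(KP)''(0)>0,\qquad M=\sup_{r>0}\frac{|(KP)'(r)|}{r}\in[\nu,\infty).$$
Fix $0<\lambda\le1/(2M)$, and set
$$\omega_j=(1-\lambda\nu)^j\omega_0<0,\qquad Z_j=-\lambda|\omega_j|P .$$
Then $Z_j'\ge0$, and $(KZ_j)'+\omega_jr\le\frac12\omega_jr<0$ for $r>0$. So $Z_j$ is $\omega_j$-admissible. Its potential is nonpositive, and hence has $\mu_m=0$. Also $\omega_j+(KZ_j)''(0)=\omega_{j+1}$.

By Lemma 9 we can successively choose $\varepsilon_0\le1$ and $\varepsilon_{j+1}\le\varepsilon_j/2$ such that each profile
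$$\theta_{j+1}=\theta_j+Z_j^{[\varepsilon_j]}$$
is admissible, has $\mu_m<1$, and satisfies $(K\theta_{j+1})''(0)=\omega_{j+1}$.

Stop at an index $N$ with $|\omega_N|\le\gamma\lambda$. Lemma 10 then gives $\varepsilon_N$ and $d$ such that
$$\theta_0+E,\qquad E=\sum_{j<N}Z_j^{[\varepsilon_j]}+\lambda\Theta_d^{[\varepsilon_N]},$$
is $m$-critical. We take all the scales so small that $E$ is supported in the central disc on which $\theta_0$ is constant.

*The size of $E$.* Before rescaling, each summand has $C^2$ norm at most $C\lambda$. Here and below $C$ is independent of $\lambda$ and $N$. Thus $\|E\|_\infty\le C\lambda\sum_j\varepsilon_j^\beta\le C\lambda$.

If $\beta<1$, summing two geometric series gives
$$|E(x)-E(y)|\le C\lambda\sum_j\min\big\{\varepsilon_j^\beta,\ \varepsilon_j^{\beta-1}|x-y|\big\}\le C\lambda|x-y|^\beta .$$
If $\beta>1$, the same two estimates apply to $\nabla E$, with exponent $\beta-1$. If $\beta=1$, the gradients of the summands have disjoint supports, so $\|\nabla E\|_\infty\le C\lambda$.

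In every case $\|E\|_{C^\beta}\le C\lambda$. For small $\lambda$, the profile $\theta_0+E$ is nonnegative and positive on its plateau. Since $\lambda$ can be arbitrarily small, Proposition 7 proves (a). ∎

### Part (b)

Decreasing $\beta$ if necessary, assume that $\beta$ and $\beta+2s>2$ are not integers. Let $\theta\in C_c^\infty(B_L)$ be a steady state with $\|\theta-\theta_0\|_{C^\beta}\le\varepsilon$. Put $\psi=K\theta$ and $\psi_0=K\theta_0$. By (S) and the formula for the kernel,
$$\|\psi-\psi_0\|_{C^2}\le C\varepsilon,\qquad |\nabla(\psi-\psi_0)(x)|\le C\varepsilon(1+|x|)^{2s-3}. \tag{16}$$

By Lemma 6 and $\int\theta_0>0$, there are $\rho,c>0$ such that
$$D^2\psi_0\le-cI\ \text{ on }B_\rho,\qquad x\cdot\nabla\psi_0\le-c|x|^{2s-2}\ \text{ for }|x|\ge\rho .$$
For small $\varepsilon$, the function $\psi$ is thus uniformly concave on $B_\rho$. It has a critical point $x_0$ there, with $|x_0|\le C\varepsilon$. Furthermore,
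$$(x-x_0)\cdot\nabla\psi(x)<0\qquad\text{for all }x\ne x_0 .$$
On $B_\rho$ this follows from concavity. Outside $B_\rho$, (16) shows that the left side differs from $x\cdot\nabla\psi_0$ by at most $C\varepsilon|x|^{2s-2}$.

So $\psi$ decreases strictly to $0$ along each ray from $x_0$. Hence $\psi>0$, and each level set $\{\psi=a\}$ with $0<a<\psi(x_0)$ is a connected smooth curve. By (1), $\theta$ is constant on each of these curves. We can therefore write $\theta=F(\psi)$, where $F$ is smooth on $(0,\psi(x_0))$ and continuous at $\psi(x_0)$. Since $\theta$ has compact support, $F$ vanishes near $0$.

Differentiating (1) at $x_0$, where $D^2\psi$ is invertible, gives $\nabla\theta(x_0)=0$. Hence $|F'(\psi)|=|\nabla\theta|/|\nabla\psi|$ is bounded near $x_0$, and $F$ is Lipschitz. Extend it by a constant above $\psi(x_0)$.

Now $(-\Delta)^s\psi=F(\psi)$ and $0<\psi=O(|x|^{2s-2})$. By (FW), $\psi$ is radial about some point, and so is $\theta=F(\psi)$. ∎
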